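\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage{parskip}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Non-uniqueness for spiral vortex sheets]{Non-uniqueness for the Birkhoff--Rott equation from logarithmic spiral vortex sheets}
\author{Claude}
\date{Autonomous unpublished manuscript}

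\begin{document}

\begin{abstract}
We study the Birkhoff--Rott equation for vortex sheets that start from concentric logarithmic spirals, with circulation growing like a small power of the distance from the centre. We prove that such a sheet can have two different evolutions. Both are self-similar, consist at each positive time of three disjoint embedded curves, satisfy the Birkhoff--Rott equation at every point of these curves, and define weak solutions of the unforced 2D Euler equations with locally finite energy. In one evolution the branches roll up together into a single algebraic spiral. In the other they separate and form three spirals. Both come from a general theorem that turns nondegenerate self-similar motions of point vortices into vortex sheets.
\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

We study vortex sheets in $\R^2=\C$ made of $M\ge1$ branches $\varrho\mapsto Z_j(\varrho,t)$, $\varrho>0$, which at time $t=0$ are concentric logarithmic spirals,
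\begin{equation}\label{data}
\begin{cases}
Z_j(\varrho,0)=\ee^{i\theta_j}\varrho^{\alpha},\\
\Gamma_j(\varrho)=2\pi g_j\varrho^p,
\end{cases}
\qquad \alpha\coloneqq 1+i\kappa,\qquad j=1,\ldots,M.
\end{equation}
Here $\kappa\in\R$, $p>0$, $g_j\in\R\setminus\{0\}$, and the angles $\theta_j$ are distinct modulo $2\pi$. The label $\varrho$ is the initial distance from the origin, and $\Gamma_j(\varrho)$ is the circulation of the part of the $j$-th branch with labels below $\varrho$. For $p<1$ the velocity is given by the Biot--Savart law
\begin{equation}\label{BS}
\overline{u(x,t)}=\frac1{2\pi i}\sum_{l=1}^M\int_0^\infty\frac{\dd\Gamma_l(\varrho)}{x-Z_l(\varrho,t)},
\end{equation}
and the sheet moves according to the Birkhoff--Rott equation
\begin{equation}\label{BR}
\partial_tZ_j(\varrho,t)=u(Z_j(\varrho,t),t),
\end{equation}
where the integral \eqref{BS} is a principal value.

We call $Z=(Z_1,\ldots,Z_M)$ a \emph{classical solution} if the following hold. The maps $Z_j$ are of class $C^1$ on $(0,\infty)^2$ and satisfy \eqref{BR} at every point. For $t>0$ the branches are pairwise disjoint embedded curves of class $C^{1,1/2}_{loc}$, and they converge uniformly to \eqref{data} as $t\to0$. Finally, $u\in C([0,\infty);L^2_{loc}(\R^2))$ is a weak solution of the Euler equations, that is $\operatorname{div}u=0$ and
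\begin{equation}\label{weak}
\int_0^\infty\!\!\int_{\R^2}u\cdot\big(\partial_t\varphi+(u\cdot\nabla)\varphi\big)=0
\end{equation}
for all divergence-free $\varphi\in C_c^\infty(\R^2\times(0,\infty);\R^2)$.

For $p=2$ the sheets \eqref{data} include the spirals of Prandtl and Alexander \cite{Al}, which remain logarithmic as they evolve. Nonsymmetric examples were investigated by Elling and Gnann \cite{EG}. Cie\'slak, Kokocki and O\.za\'nski characterized the self-similar spirals that solve the Euler equations \cite{CKO1}, and proved that nonsymmetric ones exist \cite{CKO2}. Jeong and Said \cite{JS} showed that for $p=2$ the Cauchy problem is locally well posed within the class of logarithmic spirals.

Much of the interest in spiral sheets comes from the question whether a vortex sheet determines its own future. An analytic sheet has a unique analytic evolution for a short time \cite{SSBF}. For sheets with a singular point, Pullin \cite{P89} found numerically more than one self-similar evolution of the same sheet with power-law circulation. Further numerical evidence is given in \cite{LLNZ}, and Bressan and Shen \cite{BSh} observed, for distributed vorticity, one datum that produces either one spiral or two. Self-similar solutions have been constructed rigorously by Elling \cite{E} and, for large data, in \cite{Ch2,HQSZ2}. Shao, Wei and Zhang \cite{SWZ} obtained algebraic spiral sheets with many symmetric branches. These are existence results.

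Non-uniqueness is known in other classes of solutions. Convex integration gives infinitely many weak solutions with vortex sheet data \cite{Sz,MS}, but in them the sheet is replaced at once by a zone of positive area. Unforced non-uniqueness with vorticity in $L^q$ was proved in \cite{BCK} for $q$ close to $1$, and for every finite $q$ in the recent preprints \cite{Ch1,Co,HQSZ1}; these solutions are not vortex sheets. Grotto and Pappalettera \cite{GP} showed that a point vortex can burst into three, which gives non-uniqueness among solutions whose energy is locally infinite. To our knowledge, no pair of solutions of the Birkhoff--Rott equation with the same initial sheet has been constructed before.

Our aim is to construct such a pair. We set
\[
\mu\coloneqq\frac1{2-p},\qquad\lambda(t)\coloneqq(t/\mu)^\mu,
\]
and we call a solution \emph{self-similar} if
\begin{equation}\label{ansatz}
Z_j(\varrho,t)=\lambda^\alpha\,\zeta_j\big(\log(\lambda/\varrho)\big),\qquad\lambda=\lambda(t).
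\end{equation}

\begin{theorem}[Non-uniqueness]\label{thm_main}
Let $M=3$ and $\kappa>2\sqrt2$. There exist angles $\theta_1,\theta_2,\theta_3$ and $p_0>0$ with the following property. For every $p\in(0,p_0)$ there is $g_3=-1+O(p)$ such that the sheet \eqref{data} with weights $(2,2,g_3)$ has two self-similar classical solutions. At each time $t>0$, the branches of the first solution spiral into one common point, the branches of the second spiral into three distinct points, and the two velocity fields are different.
\end{theorem}

Both solutions are given by a more general result. Since $\dot\lambda=\lambda^{p-1}$ and $\alpha+\overline\alpha=2$, the ansatz \eqref{ansatz} gives $u(x,t)=\lambda^{p-\overline\alpha}U(\lambda^{-\alpha}x)$ and turns \eqref{data}--\eqref{BR} into
\begin{equation}\label{profile}
\frac{\mathrm d\zeta_j}{\mathrm ds}=U(\zeta_j)-\alpha\zeta_j,\qquad
\overline{U(y)}=-i\sum_{l=1}^Mg_l\int_\R\frac{p\,\ee^{-ps}\dd s}{y-\zeta_l(s)},\qquad
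\lim_{s\to-\infty}\ee^{\alpha s}\zeta_j(s)=\ee^{i\theta_j}.
\end{equation}
As $p\to0$ the measure $p\,\ee^{-ps}\dd s$ moves towards $s=+\infty$. Formally, each branch then becomes a point vortex with a passive tail. To describe this limit we set, for $b\in\C^N$ with distinct entries and $C\in\R^N$,
\[
U^p_{b,C}(y)\coloneqq\sum_{k=1}^N\frac{iC_k|y-b_k|^p}{\overline{y-b_k}},\qquad
F^p_k(b,C)\coloneqq\sum_{l\ne k}\frac{iC_l|b_k-b_l|^p}{\overline{b_k-b_l}}-\alpha b_k .
\]
The equation $F^0(b,C)=0$ says that point vortices of circulations $2\pi C_k$, placed at $(2t)^{\alpha/2}b_k$, solve the point vortex system.

Given $\kappa$ and the angles $\theta_j$, a \emph{skeleton} consists of distinct \emph{centres} $b_1^*,\ldots,b_N^*$, weights $g_j^*\neq0$, and a map $j\mapsto k(j)\in\{1,\ldots,N\}$ such that, with $C_k(g)\coloneqq\sum_{k(j)=k}g_j$,
\begin{itemize}
\item[(S1)] $C_k(g^*)\ne0$ for all $k$, and $F^0(b^*,C(g^*))=0$;
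\item[(S2)] for each $j$, the trajectory $\zeta_j^*$ of $V^*(y)\coloneqq U^0_{b^*,C(g^*)}(y)-\alpha y$ with $\ee^{\alpha s}\zeta^*_j(s)\to\ee^{i\theta_j}$ as $s\to-\infty$ converges to $b^*_{k(j)}$ in forward time.
\end{itemize}
For every angle there is exactly one trajectory with this behaviour at $-\infty$, by the contraction principle applied to $\ee^{\alpha s}\zeta$. The skeleton is \emph{nondegenerate along} a real subspace $E\subset\C^N\times\R^M$ if the differential of $(b,g)\mapsto F^0(b,C(g))$ at $(b^*,g^*)$ restricts to an isomorphism $L\colon E\to\C^N$.

\begin{theorem}\label{thm_skeleton}
Suppose that a skeleton is nondegenerate along $E$. Then there exist $p_0,K>0$ such that, for every $p\in(0,p_0)$ and every $g^\circ\in\R^M$ with $|g^\circ-g^*|\le\sqrt p$, there is $(b,g)\in(b^*,g^\circ)+E$ with
\begin{equation}\label{close}
|b-b^*|+|g-g^*|\le K\big(p+|g^\circ-g^*|\big)
\end{equation}
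for which the sheet \eqref{data} has a self-similar classical solution. Its $j$-th branch spirals into $x_{k(j)}(t)$, where $x_k(t)\coloneqq\lambda^\alpha b_k$, at a distance comparable to the winding angle raised to the power $-\mu$. For $t>0$ the velocity is unbounded near each of the $N$ points $x_k(t)$ and locally bounded elsewhere.
\end{theorem}

\begin{remark}\label{rem_one}
Let $M$, $\kappa$ and the angles be arbitrary, and let $\sum_jg_j^*\ne0$. Then $N=1$, $b^*=0$ is a skeleton, because $|y|$ decays like $\ee^{-s}$ along every trajectory of $V^*$. As $F^0=-\alpha b$, it is nondegenerate along $E=\C\times\{0\}$. Thus, for small $p$, every spiral \eqref{data} with $\sum_jg_j\neq0$ rolls up into a single algebraic spiral. No symmetry and no relation between the parameters is needed.
\end{remark}

\begin{remark}
The sheets in Theorem~\ref{thm_main} are unbounded, like those in \cite{CKO2,P89}, and their energy is only locally finite. The weights have both signs, $g_3$ depends on $p$, and $p_0$ is not explicit. We do not treat the straight initial sheets of \cite{P89}.
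\end{remark}

The main difficulty lies near the centres, where a branch winds infinitely often. At winding angle $\sigma$ and distance $r$ from the centre, consecutive turns are only $r/\sigma$ apart, and our bound on the deformation of each turn is much larger than this gap. Two observations make the problem tractable. First, the position of a turn is determined by the value of the stream function on it, so a pointwise bound on the velocity suffices to keep the turns in order. Second, the Plemelj--Privalov theorem, applied to one turn at a time, needs no lower bound on the gaps, and one integration by parts then captures the cancellation between the turns.

Some ingredients come from earlier work. Replacing the inner turns by a point vortex is a numerical device used by Pullin \cite{P78}. Following the stream function along the trajectories of the similarity field is central in Elling's construction \cite{E}. The self-similar triangles that we use are classical \cite{Ar}, and their use as a source of non-uniqueness is due to \cite{GP}.

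\subsection{Proof of Theorems~\ref{thm_main} and \ref{thm_skeleton}}\label{sec_sketch}

We now give the argument, leaving the verification of the individual claims to Sections~\ref{sec_centre}--\ref{sec_app}. We write $v\wedge v'\coloneqq\im(\overline vv')$ and regard gradients as complex numbers, so that $\nabla^\perp=i\nabla$ and
\begin{equation}\label{wedge}
(i\nabla\Psi)(\gamma)\wedge\gamma'=-(\Psi\circ\gamma)'
\end{equation}
along any curve $\gamma$. The norms of $C^{0,1/2}([\sigma,\sigma+1])$ and $C^{1,1/2}([\sigma,\sigma+1])$ are denoted by $\|\cdot\|_{0,\sigma}$ and $\|\cdot\|_{1,\sigma}$. We assume that $p\le1/10$ and we set
\[
\nu\coloneqq\tfrac32+\tfrac p4,\qquad\text{so that}\qquad\mu\nu=\tfrac34+\mu p .
\]
We first fix a small $\delta>0$ and then take $p$ small in terms of $\delta$. The constants implied by $O(\cdot)$, $\lesssim$ and $\sim$ do not depend on $\delta$ or $p$.

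\noindent\texttt{Step 1.} We choose coordinates along the skeleton. In Section~\ref{sec_centre} we find a large $\sigma_0$ and smooth regular parametrizations $\gamma_j^*(\sigma)$, $\sigma\in\R$, of the trajectories $\zeta_j^*$ such that, with $k=k(j)$,
\[
|\gamma_j^*(\sigma)|=\ee^{-\sigma}\quad(\sigma\le-\sigma_0),\qquad
\gamma_j^*(\sigma)=b_k^*+r_j^*(\sigma)\ee^{\pm i\sigma}\quad(\sigma\ge\sigma_0).
\]
The sign is that of $C_k(g^*)$. We write all formulas near a centre for the sign $+$; the other case reduces to this one by complex conjugation. The branches ending at one centre can be listed as $j_1,\ldots,j_n$ so that
\begin{equation}\label{order}
r^*_{j_1}(\sigma)>\ldots>r^*_{j_n}(\sigma)>r^*_{j_1}(\sigma+2\pi),\qquad\sigma\ge\sigma_0.
\end{equation}
For a family of functions $\varphi_j$, we let $\varphi_j^+$ refer to the next turn inwards: $\varphi^+_{j_m}\coloneqq\varphi_{j_{m+1}}$ for $m<n$, and $\varphi^+_{j_n}\coloneqq\varphi_{j_1}(\cdot+2\pi)$.

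Take a smooth map $\Phi_j^*(\sigma,w)$ such that $\Phi^*_j(\cdot,0)=\gamma_j^*$, the vector $\partial_w\Phi^*_j(\cdot,0)$ is transversal to $\gamma_j^*$, and
\[
\Phi_j^*=\gamma_j^*\,\ee^{\pm iw}\quad(\sigma\le-\sigma_0),\qquad
\Phi_j^*=b_k^*+(\gamma_j^*-b_k^*)\,\ee^{w}\quad(\sigma\ge\sigma_0).
\]
Here the sign is chosen so that the orientations at the two ends agree. For $b$ near $b^*$ we put $\Phi_j\coloneqq\Phi_j^*+\vartheta(\sigma)(b_k-b_k^*)$, where $\vartheta$ is smooth, vanishes for $\sigma\le-\sigma_0$ and equals $1$ for $\sigma\ge\sigma_0$. We look for branches of the form
\[
\gamma_j(\sigma)=\Phi_j(\sigma,w_j(\sigma)).
\]
For a vector $v$ at the point $y=\Phi_j(\sigma,w)$, let $v^\sigma$ be its first component in the basis $\partial_\sigma\Phi_j,\partial_w\Phi_j$. Thus $v^\sigma=-\re(v/y)$ for $\sigma\le-\sigma_0$, and $v^\sigma=\im(v/(y-b_k))$ for $\sigma\ge\sigma_0$.

\noindent\texttt{Step 2.} We generate the branches from a small forcing. Fix $\chi\in C_c^\infty(\C)$ with small support, equal to $1$ near the origin. For $v\in\C$ the field
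\[
X_k[v]\coloneqq i\nabla\big(\chi(y-b_k)\,(y-b_k)\wedge v\big)
\]
is divergence-free, equals $v$ near $b_k$, and vanishes near the other centres. We define
\begin{equation}\label{defV}
V\coloneqq U^p_{b,C}-\alpha y-\sum_kX_k[F_k^p(b,C)],
\end{equation}
and, given real functions $f_j,h_j$, we solve for $w_j$ and $s_j$ the system
\begin{equation}\label{ode}
V(\gamma_j)\wedge\gamma_j'=f_j',\qquad\frac1{s_j'}=V(\gamma_j)^\sigma+h_j,\qquad
\lim_{\sigma\to-\infty}w_j=\lim_{\sigma\to-\infty}(s_j-\sigma)=0 .
\end{equation}
If $W=i\nabla\Psi$, $f_j'=(\Psi\circ\gamma_j)'$ and $h_j=W(\gamma_j)^\sigma$, then by \eqref{wedge} these equations say that
\begin{equation}\label{traj}
\gamma_j'=s_j'\,(V+W)(\gamma_j).
\end{equation}

Let $\X$ be the set of all $(a,c,f,h)$ with $a\in E$, $c\in\R^N$, $|a|\le\delta$, $|c|\le\delta$, and
\begin{equation}\label{defX}
\begin{aligned}
&\|f_j\|_{1,\sigma}\le\delta\ee^{-\sigma},\qquad\|h_j\|_{0,\sigma}\le\delta\ee^{\sigma}&&\text{for }\sigma\le1,\\
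&\|f_j\|_{1,\sigma}\le\delta\sigma^{-\mu\nu},\qquad\|h_j\|_{0,\sigma}\le\delta\sigma^{1/4}&&\text{for }\sigma\ge1,\\
&|f_j(\sigma)-f_j^+(\sigma)|\le\delta\sigma^{-1-\mu\nu}&&\text{for }\sigma\ge\sigma_0.
\end{aligned}
\end{equation}
To an element of $\X$ we attach the parameters $(b,g)\coloneqq(b^*,g^\circ)+a$ and $C\coloneqq C(g)+c$. In Section~\ref{sec_branches} we show that \eqref{ode} then defines disjoint embedded spirals, and that the limits
\[
\tau_j\coloneqq\lim_{\sigma\to\infty}\big(s_j+\log|\gamma_j-b_{k(j)}|\big)
\]
exist and are $O(1)$.

\noindent\texttt{Step 3.} We estimate the velocity $U$ given by the integral in \eqref{profile} with $\zeta_j\coloneqq\gamma_j\circ s_j^{-1}$. Let
\begin{equation}\label{defW0}
\widehat C_k\coloneqq\sum_{k(j)=k}g_j\ee^{-p\tau_j},\qquad W_0\coloneqq U-U^p_{b,\widehat C}.
\end{equation}
In Section~\ref{sec_velocity} we prove that $W_0$ has a limit $W_0(b_k)$ at each centre, that
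\[
|W_0|\lesssim p,\qquad|W_0(y)-W_0(b_k)|\lesssim p\,|y-b_k|^{\nu-1},
\]
and that its traces on the sheet obey the corresponding H\"older bounds.

\noindent\texttt{Step 4.} We use $W_0$ to define a new element of $\X$, and we apply the Schauder--Tychonoff theorem (Section~\ref{sec_fixed}). This gives $(b,g)$ satisfying \eqref{close} and a solution of \eqref{profile} such that
\begin{equation}\label{global}
\zeta_j(s)=\ee^{i\theta_j-\alpha s}+O(1)\quad(s\in\R),\qquad|U(y)|\lesssim\sum_k|y-b_k|^{p-1},
\end{equation}
and, near each centre, with $C_k\neq0$,
\begin{equation}\label{local}
U(b_k+z)=\frac{iC_k|z|^p}{\overline z}+\alpha b_k+O(|z|^{1/2}).
\end{equation}

\noindent\texttt{Step 5.} We deduce from \eqref{global} and \eqref{local} that \eqref{ansatz} is a classical solution (Section~\ref{sec_app}). The shape of the spirals is given by Proposition~\ref{prop_branches}, and the statement about the velocity follows from \eqref{global} and \eqref{local}. This proves Theorem~\ref{thm_skeleton}.

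\noindent\texttt{Step 6.} For $\kappa>2\sqrt2$ we find, in Section~\ref{sec_three}, angles $\theta_1,\theta_2,\theta_3$ and a skeleton with $N=3$ and $g^*=(2,2,-1)$. It is nondegenerate along a subspace $E$ on which $g_1=g_2=0$. Theorem~\ref{thm_skeleton} with $g^\circ=g^*$ gives weights $g=(2,2,g_3)$, $g_3=-1+O(p)$, and a solution with three centres.

For small $p$ we have $|g-g^*|\le\sqrt p$. We may therefore apply Theorem~\ref{thm_skeleton} again, now to the skeleton of Remark~\ref{rem_one} with the same angles and with $g^\circ=g$. Since $E=\C\times\{0\}$ there, the weights do not change. We obtain a solution with the same initial sheet and one centre. The two velocities are unbounded near three points and near one point, respectively, which proves Theorem~\ref{thm_main}.

The remaining sections follow the order of these steps, except that Step~5 is carried out in the Appendix.

\section{Trajectories near a centre}\label{sec_centre}

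This section justifies Step~1. Near a centre $b_k$ we write $z=y-b_k$, $r=|z|$ and $C=C_k>0$. Because of the last term in \eqref{defV},
\begin{equation}\label{Vlocal}
V=i\nabla\Big(C\,\frac{r^p-1}p+H(z)\Big)-z,\qquad H(0)=0,\quad\nabla H(0)=0,
\end{equation}
where $H$ is smooth, with uniformly bounded derivatives. We allow $p=0$ and then read $(r^p-1)/p$ as $\log r$, so that \eqref{Vlocal} covers $V^*$ as well. For a curve $z=r(\sigma)\ee^{i\sigma}$ we have $z\wedge z'=r^2$. Hence, by \eqref{wedge}, the first equation in \eqref{ode} becomes
\begin{equation}\label{core}
Y'=-r^2,\qquad Y\coloneqq C\,\frac{r^p-1}p+H(r\ee^{i\sigma})+f .
\end{equation}
If $H=f=0$, then one solution is the algebraic spiral $r=R(\sigma)\coloneqq(\mu C/\sigma)^\mu$.

\begin{lemma}\label{lem_core}
For every $A\geq1$ there exist $\sigma_*$ and $K_A$, uniform in $p\in[0,1/10]$ and in $(b,C)$ near their skeleton values, with the following property. Let $\sigma_1\ge\sigma_*$ and $\|f\|_{1,\sigma}\le\sigma^{-\mu\nu}$ for $\sigma\ge\sigma_1$. If $q\coloneqq\log(r/R)$ satisfies $|q(\sigma_1)|\le A\sigma_1^{-3/4}$, then the solution of \eqref{core} exists on $[\sigma_1,\infty)$ and $\|q\|_{1,\sigma}\le K_A\sigma^{-3/4}$ there.
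\end{lemma}

\begin{proof}
Let $m\coloneqq CR^p=\sigma R^2/\mu\sim\sigma^{-\mu p}$ and $x\coloneqq\big(Y-C(R^p-1)/p\big)/m$. Since $m'=-\mu pm/\sigma$, equation \eqref{core} is equivalent to
\begin{equation}\label{xq}
x=\frac{\ee^{pq}-1}p+\frac{H(R\ee^{q+i\sigma})+f}m,\qquad\sigma x'=\mu p\,x-\mu(\ee^{2q}-1).
\end{equation}
Suppose that $|q|\le\sigma^{-3/8}$. Then $H/m$ and its derivatives in $(q,\sigma)$ are $O(\sigma^{-1})$, and $\|f/m\|_{1,\sigma}\lesssim\sigma^{-3/4}$. So the first relation can be solved for $q$, and $x=q+O(\sigma^{-3/4})$. As $\mu(2-p)=1$, the second relation gives $(\sigma x)'=O(\sigma^{-3/4})$. Integrating, we obtain
\[
|q|\le(A+K')\sigma^{-3/4},
\]
with $K'$ independent of $A$. This is less than $\sigma^{-3/8}$ if $\sigma_*$ is large, so the assumption persists for all $\sigma\ge\sigma_1$.

Now $x'=O(\sigma^{-7/4})$, and differentiation of the first relation in \eqref{xq} gives $q'=O(\sigma^{-3/4})$. By the second relation $x'$ is then Lipschitz with constant $O(\sigma^{-7/4})$. The differentiated first relation yields the H\"older bound for $q'$.
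\end{proof}

We apply the lemma to $V^*$, with $p=0$ and $f=0$. Near a centre the angular velocity is $C/r^2+O(1)$, so the trajectories can be parametrized by the angle, and they satisfy \eqref{core}. A point close to the centre can be written as $r\ee^{i\sigma_1}$ with $|\sigma_1-C/(2r^2)|\le\pi$, and then $q(\sigma_1)=O(1/\sigma_1)$. It follows that
\begin{equation}\label{attract}
\text{every trajectory of $V^*$ that comes close enough to a centre converges to it.}
\end{equation}
It also follows that $q=O(\sigma^{-3/4})$ along each $\zeta_j^*$ as $\sigma\to\infty$. Adding a fixed multiple of $2\pi$ to the angle does not affect this bound.

For the branches ending at one centre, the functions $r_j^*(\cdot+2\pi n)$, $n\in\mathbb Z$, are distinct solutions of one $2\pi$-periodic scalar equation. They are therefore strictly ordered, and $r_j^*(\sigma+2\pi)<r_j^*(\sigma)$ because $r_j^*\to0$. Fix one branch $j_1$. For any other branch $j$, exactly one determination of the angle places $r^*_j$ between $r^*_{j_1}(\cdot+2\pi)$ and $r^*_{j_1}$. This gives \eqref{order} for large $\sigma$.

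We fix $A$ such that $|q|\le\frac A2\sigma^{-3/4}$ along all $\zeta_j^*$ for large $\sigma$, and then we take $\sigma_0\ge\sigma_*$ large. In particular, $K_A\sigma_0^{-3/4}$ is small, \eqref{Vlocal} holds on the disc of radius $2R(\sigma_0)$, and $|V^*+\alpha y|\le|y|/10$ for $|y|\ge\ee^{\sigma_0}$. As $V^*\ne0$ along $\zeta_j^*$, the parametrizations required in Step~1 exist.

\section{The branches}\label{sec_branches}

Here we solve \eqref{ode}. We write $z_j\coloneqq\gamma_j-b_{k(j)}$ and $r_j\coloneqq|z_j|$, and we set $\ell(\sigma)\coloneqq\ee^{-\sigma}$ for $\sigma\le1$ and $\ell(\sigma)\coloneqq\sigma^{-\mu}$ for $\sigma>1$.

\begin{proposition}\label{prop_branches}
If $\delta$ and $p$ are small, then for every element of $\X$ the system \eqref{ode} has a unique solution on $\R$, and the following hold.
\begin{enumerate}
\item[(i)] The curves $\gamma_j$ are injective and pairwise disjoint, and $\gamma_j$ stays at distance $\gtrsim1$ from $b_k$ for $k\ne k(j)$. Moreover,
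\[
r_j(\sigma)\sim\|z_j\|_{1,\sigma}\sim\ell(\sigma),\qquad|z_j(\sigma)-z_j(\sigma')|\gtrsim\ell(\sigma)|\sigma-\sigma'|\quad\text{if }|\sigma-\sigma'|\le4.
\]
\item[(ii)] For $\sigma\le\sigma_0$ we have $\gamma_j=\ee^{i\theta_j-\alpha\sigma}+O(1)$, $s_j=\sigma+O(\ee^\sigma)$ and $s_j'\sim\|s_j'\|_{0,\sigma}\sim1$.
\item[(iii)] For $\sigma\ge\sigma_0$ we have $s_j'>0$ and, with some $\tau_j=O(1)$,
\[
\|\log(r_j/R)\|_{1,\sigma}+\|\sigma s_j'/\mu-1\|_{0,\sigma}+\|s_j+\log R-\tau_j\|_{0,\sigma}\lesssim\sigma^{-3/4}.
\]
\item[(iv)] For $\sigma\ge\sigma_0$ we have $\log(r_j/r_j^+)\sim1/\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\sigma\le-\sigma_0$ we write $\gamma_j=\ee^{-\alpha\sigma+i\phi}$ and $\beta\coloneqq U^p_{b,C}(\gamma_j)/\gamma_j$. Then \eqref{ode} reads
\[
(1-\re\beta)\,\phi'=-\im(\alpha\overline\beta)-\ee^{2\sigma}f_j',\qquad1/s_j'=1-\re\beta+h_j,\qquad\phi(-\infty)=\theta_j .
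\]
The quantities $\beta$, $\partial_\phi\beta$, $\ee^{2\sigma}f_j'$ and $h_j$ are $O(\ee^\sigma)$. Hence there is a unique solution, and it satisfies (ii) in this range.

On a bounded interval of $\sigma$, the first equation in \eqref{ode} is a regular scalar equation for $w_j$, because $V^*\wedge\partial_w\Phi_j^*\ne0$ along $\gamma_j^*$. By continuous dependence, for every fixed $\sigma_2$ the solution exists on $(-\infty,\sigma_2]$ if $\delta+p$ is small, and $w_j\to0$ in $C^1((-\infty,\sigma_2])$ as $\delta+p\to0$. The H\"older bounds for $w_j'$ and $s_j'$ follow from the equations. This proves (ii).

In particular, Lemma~\ref{lem_core} applies with $\sigma_1=\sigma_0$. It gives the global solution and the first bound in (iii). By \eqref{Vlocal} and \eqref{defX},
\[
1/s_j'=Cr_j^{p-2}+\im\big(i\nabla H(z_j)/z_j\big)+h_j=\frac\sigma\mu\big(1+O(\sigma^{-3/4})\big)
\]
in the norm $\|\cdot\|_{0,\sigma}$, and this expression is positive by the choice of $\sigma_0$ and $\delta$. The second bound follows, and the third is obtained from it by integration, since $R'/R=-\mu/\sigma$.

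For (iv), let $d\coloneqq\log(r_j/r_j^+)$ and $D\coloneqq(Y_j-Y_j^+)/R^2$, with $Y_j$ as in \eqref{core}. The points $z_j(\sigma)$ and $z_j^+(\sigma)$ lie on one ray, and $\log(r^+_j/R)=O(\sigma^{-3/4})$. The mean value theorem, the last line of \eqref{defX} and \eqref{core} therefore give
\[
D=\frac{\sigma d}\mu\big(1+O(\sigma^{-3/4})\big)+O(\delta\sigma^{-3/4}),\qquad
D'=-2d\big(1+O(\sigma^{-3/4})\big)+\frac{2\mu}\sigma D .
\]
The leading terms in $D'$ cancel, and so $|D'|\lesssim\sigma^{-7/4}(|D|+\delta)$. By \eqref{order} and the closeness to the skeleton, $D(\sigma_0)\sim1$. For small $\delta$, Gronwall's inequality shows that $D\sim1$ on $[\sigma_0,\infty)$, which is (iv).

It remains to prove (i). By (iv), the parts $\{\sigma\ge\sigma_0\}$ of the branches are injective and disjoint. By (iii) we can fix $\sigma_2$ so large that the parts $\{\sigma\ge\sigma_2\}$ are closer to the centres than any of the parts $\{\sigma\le\sigma_0\}$. The parts $\{\sigma\le\sigma_2\}$ are $C^1$-close to those of the skeleton, in logarithmic coordinates near infinity. The latter are disjoint embedded curves, asymptotic to distinct logarithmic spirals. Hence the whole sheet is embedded. The estimates in (i) follow from the polar forms of $\gamma_j$ at the two ends, and from the $C^1$-closeness in between.
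\end{proof}

\section{The velocity}\label{sec_velocity}

We now prove the claims of Step~3. We use the following form of the Plemelj--Privalov theorem, see \cite[Chapter~2]{Mu}.

\begin{lemma}\label{lem_PP}
Let $\gamma\colon[-2,2]\to\C$ satisfy $\|\gamma'\|_{C^{0,1/2}}\le B$ and $|\gamma(\sigma)-\gamma(\sigma')|\ge|\sigma-\sigma'|/B$. Let $\varphi$ be supported in $[-1,1]$, with $\|\varphi\|_{C^{0,1/2}}\le1$. Then the function
\[
I(y)\coloneqq\int\frac{\varphi(\sigma)\dd\sigma}{y-\gamma(\sigma)}
\]
has continuous traces on both sides of $\gamma$. Their mean is the principal value, and the right trace minus the left trace equals $2\pi i\varphi/\gamma'$. Moreover, $|I|\le K_B$, and $|I(y)-I(y')|\le K_Bl^{1/2}$ whenever $y,y'$ are joined by a path of length $l$ that does not cross $\gamma$. The path may run along one side of $\gamma$.
\end{lemma}

For a function $G$ defined off the sheet and a weight $\omega$, we write $G=\OO(\omega)$ if $|G|\lesssim\omega$ and if, on each arc $\gamma_l([\sigma,\sigma+1])$, both traces of $G$ have norm $\|\cdot\|_{0,\sigma}\lesssim\omega$. Our weights depend on the distance to a centre. By Proposition~\ref{prop_branches}(i), on such an arc this distance changes by a bounded factor and dominates the speed $|\gamma_l'|$. In particular $(y-b_k)^{\pm1}=\OO(|y-b_k|^{\pm1})$.

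\begin{proposition}\label{prop_velocity}
For every element of $\X$, the field $W_0$ in \eqref{defW0} has a limit at each centre, and
\[
W_0=\OO(p),\qquad W_0-W_0(b_k)=\OO\big(p\,|y-b_k|^{\nu-1}\big).
\]
Moreover, $|U(y)|\lesssim\sum_k|y-b_k|^{p-1}$.
\end{proposition}

\begin{proof}
Fix a branch $j$ and write $k=k(j)$, $z=y-b_k$, $r=|z|$ and $B\coloneqq\ee^{-ps_j}s_j'$. The contribution of this branch to $\overline{W_0}$ is $-ipg_jJ$, where
\[
J(z)\coloneqq\int_\R\frac{B\dd\sigma}{z-z_j(\sigma)}-\frac{\ee^{-p\tau_j}r^p}{p\,z}.
\]
We need to show that $J=\OO(1)$, and that near each centre $b_l$ it is a bounded constant plus $\OO(|y-b_l|^{\nu-1})$.

Let $\chi_n(\sigma)=\chi_0(\sigma-n)$, $n\in\mathbb Z$, be a smooth partition of unity with $\chi_0$ supported in $[-1,1]$. For any density $\varphi$,
\begin{equation}\label{piece}
\int\frac{\chi_n\varphi\dd\sigma}{z-z_j}=\OO\bigg(\frac{\|\chi_n\varphi\|_{C^{0,1/2}}}{\max(\ell(n),r)}\bigg).
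\end{equation}
Indeed, this is immediate if $r$ is much larger or much smaller than $\ell(n)$. Otherwise we rescale by $\ell(n)$ and apply Lemma~\ref{lem_PP}, using that no arc of the sheet crosses $\gamma_j$. Note that the distance between the turns does not enter \eqref{piece}.

Let $\chi_+(\sigma)$ be smooth, equal to $0$ for $\sigma\le\sigma_0$ and to $1$ for $\sigma\ge\sigma_0+1$. Fix a small $r_0$ such that the disc $\{r\le2r_0\}$ meets only the parts $\{\sigma\ge\sigma_0+10\}$ of the branches that end at $b_k$.

{\bf The outer part.} By \eqref{piece} and Proposition~\ref{prop_branches}(ii), the density $(1-\chi_+)B$ contributes
\begin{equation}\label{outer}
\OO\bigg(\sum_{n\le\sigma_0+2}\frac{\ee^{-pn}}{\max(\ee^{-n},r)}\bigg)=\OO(1).
\end{equation}
This contribution is holomorphic in a fixed neighbourhood of each centre $b_l$, so there it is a bounded constant plus $\OO(|y-b_l|)$. The sum in \eqref{outer} is also $\lesssim r^{p-1}/p$ for $r\ge1$.

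{\bf The inner part, for $r\ge r_0$.} We have $\|B\|_{0,\sigma}\lesssim1/\sigma$ for $\sigma\ge\sigma_0$, and hence, by \eqref{piece},
\[
\int\frac{\chi_+B\dd\sigma}{z-z_j}-\frac1z\int\chi_+B\dd\sigma=\frac1z\int\frac{\chi_+Bz_j\dd\sigma}{z-z_j}=\OO\bigg(\frac1{r^2}\sum_{n\ge1}n^{-1-\mu}\bigg)=\OO(r^{-2}).
\]
Since $pB=-(\ee^{-ps_j})'$, we have $p\int\chi_+B=1+O(p)$. The function $(\ee^{-p\tau_j}r^p-1)/(pz)$ is bounded for $r\ge r_0$, and its gradient is $O(1/r)$, uniformly in $p$. Thus the rest of $J$ is $\OO(1)$ in this region, and it is uniformly Lipschitz near the other centres. These bounds and \eqref{outer} also show that $|U|\lesssim|y|^{p-1}$ for large $|y|$.

{\bf The inner part, for $r\le2r_0$.} For a density $\varphi$ supported in $[\sigma_0,\infty)$ we define
\[
T\varphi(z)\coloneqq z^2\int\frac{\varphi\dd\sigma}{z_j\,(z-z_j)} .
\]
If $\|\varphi\|_{0,\sigma}\lesssim\sigma^{-1-\mu\nu}$, then \eqref{piece} and $1<\nu<2$ give
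\begin{equation}\label{T}
T\varphi=\OO\bigg(\sum_{n\ge1}\frac{\ell(n)^\nu}n\min\Big(\frac r{\ell(n)},\frac{r^2}{\ell(n)^2}\Big)\bigg)=\OO(r^\nu),\qquad\int\frac{|\varphi|}{r_j}\dd\sigma\lesssim1 .
\end{equation}
As $z_j'/(iz_j)=1-i(\log r_j)'$, Proposition~\ref{prop_branches}(iii) allows us to write
\[
\chi_+B=B_0\,\frac{z_j'}{iz_j}+\varphi,\qquad B_0\coloneqq\chi_+\,\ee^{-p\tau_j}\frac{\mu R^p}\sigma,\qquad\|\varphi\|_{0,\sigma}\lesssim\sigma^{-1-\mu\nu}.
\]
By \eqref{T}, the density $\varphi$ contributes
\[
\int\frac{\varphi\dd\sigma}{z-z_j}=-\int\frac\varphi{z_j}\dd\sigma+\frac{T\varphi}z=\text{const}+\OO(r^{\nu-1}).
\]

The main term contributes $G(z)/z$, where
\[
G(z)\coloneqq\frac1i\int B_0\,\frac z{z-z_j}\,\frac{z_j'}{z_j}\dd\sigma .
\]
The kernel $z/(z-\xi)$ is homogeneous of degree zero, so $z\partial_z$ acts on it as $-\xi\partial_\xi$. Differentiating in $z$ and integrating by parts in $\sigma$, we obtain
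\[
zG'(z)=\frac1i\int B_0'\,\frac z{z-z_j}\dd\sigma=c_1z-iT(B_0'),\qquad c_1\coloneqq i\int\frac{B_0'}{z_j}\dd\sigma .
\]
Since $\|B_0'\|_{0,\sigma}\lesssim\sigma^{-2-\mu p}\le\sigma^{-1-\mu\nu}$, the bounds \eqref{T} apply to $B_0'$. Thus $c_1=O(1)$ and
\begin{equation}\label{Gprime}
G'-c_1=\OO(r^{\nu-1}).
\end{equation}

We recover $G$ by integrating along the segment $[0,z]$. By \eqref{piece},
\[
|G|\lesssim\sum_{n\ge1}n^{-1-\mu p}\min(1,r/\ell(n)),
\]
which tends to $0$ as $r\to0$, because $p>0$. By Proposition~\ref{prop_branches}(iv), the segment meets the $j$-th branch at parameters $\sigma_z+2\pi n$, $n\ge0$, where $r_j(\sigma_z)<r<r_j(\sigma_z-2\pi)$. At an outward crossing $G$ jumps by $2\pi B_0$, by Lemma~\ref{lem_PP}. Hence
\[
G(z)=2\pi\sum_{n\ge0}B_0(\sigma_z+2\pi n)+c_1z+O(r^\nu).
\]
The function $B_0$ is decreasing in this range, so the first term equals
\[
\int_{\sigma_z}^\infty B_0\dd\sigma+O(B_0(\sigma_z))=\frac{\ee^{-p\tau_j}R(\sigma_z)^p}p+O(r^\nu).
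\]
Finally, $\log(R(\sigma_z)/r)=O(\sigma_z^{-3/4})$ and $r^p\sigma_z^{-3/4}\sim r^\nu$. We conclude that
\begin{equation}\label{G}
G(z)-\frac{\ee^{-p\tau_j}r^p}p-c_1z=O(r^\nu).
\end{equation}
Along either side of any arc of the sheet in our disc, the $\sigma$-derivative of the left-hand side is also $O(r^\nu)$. This follows from \eqref{Gprime} and from $|(r_l^p/p)'|\lesssim r_l^p\sigma^{-3/4}$. So \eqref{G} holds with $\OO$ in place of $O$. Dividing by $z$ completes the estimate of $J$. The bound for $U$ on bounded sets follows from $|W_0|\lesssim p$.
\end{proof}

\section{The fixed point}\label{sec_fixed}

This section carries out Step~4. Given $(a,c,f,h)\in\X$, we set
\[
W\coloneqq W_0-\sum_kX_k[W_0(b_k)],\qquad v_k\coloneqq F_k^p(b,\widehat C)+W_0(b_k).
\]
The field $W$ is bounded and divergence-free, so $W=i\nabla\Psi$ for a Lipschitz function $\Psi$. On the sheet we let $W$ denote the mean of its two traces. We define a new element by
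\[
\widehat a\coloneqq a-L^{-1}v,\qquad\widehat c\coloneqq\widehat C-C(g),\qquad
\widehat f_j\coloneqq\Psi\circ\gamma_j-\Psi(b_{k(j)}),\qquad\widehat h_j\coloneqq W(\gamma_j)^\sigma .
\]
The derivative of $\Psi$ along $\gamma_j$ can be computed from either side, and so $\widehat f_j'=-W\wedge\gamma_j'$.

{\bf The map preserves $\X$.} By Proposition~\ref{prop_velocity}, $W=\OO(p)$, and $W=\OO(p|y-b_k|^{\nu-1})$ for each $k$. For $\sigma\le1$ this gives
\[
\|\widehat f_j\|_{1,\sigma}\lesssim p\,\ee^{-\sigma},\qquad\|\widehat h_j\|_{0,\sigma}\lesssim p\,\ee^\sigma .
\]
For $\sigma\ge1$ we have $r_j\sim\sigma^{-\mu}$, and we obtain
\[
\|\widehat f_j\|_{1,\sigma}\lesssim p\,r_j^\nu\sim p\,\sigma^{-\mu\nu},\qquad\|\widehat h_j\|_{0,\sigma}\lesssim p\,r_j^{\nu-2}\sim p\,\sigma^{1/4}.
\]
For $\sigma\ge\sigma_0$ the points $z_j(\sigma)$ and $z_j^+(\sigma)$ lie on one ray, at distance $\lesssim r_j/\sigma$ from each other. Therefore $|\widehat f_j-\widehat f_j^+|\lesssim p\,\sigma^{-1-\mu\nu}$. Next, $\tau_j=O(1)$ implies $\widehat c=O(p)$. Consequently
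\begin{equation}\label{newton}
v=F^0(b,C(g))+O(p)=La+O\big(|a|^2+|g^\circ-g^*|+p\big),
\end{equation}
so that $|\widehat a|\lesssim\delta^2+\sqrt p$. If $\delta$ is small and then $p$ is small, the new element belongs to $\X$.

{\bf Compactness and continuity.} We equip $\X$ with the topology of locally uniform convergence of $f$ and $h$. It is then a convex subset of a Fr\'echet space, and it is compact by the Arzel\`a--Ascoli theorem.

Consider a convergent sequence in $\X$. By \eqref{defX} the functions $f_j$ converge in $C^1_{loc}$. Since the solution of \eqref{ode} is unique and the bounds of Proposition~\ref{prop_branches} are uniform, $\gamma_j$ and $s_j$ converge in $C^1_{loc}$, and the numbers $\tau_j$ converge. As $p$ is fixed, the tails of the integrals defining $U$ are uniformly small. So $U$ converges locally uniformly away from the limiting sheet and its centres. The uniform H\"older bounds at the centres (Proposition~\ref{prop_velocity}) and on each side of the sheet (Lemma~\ref{lem_PP}) extend this convergence to the values $W_0(b_k)$ and to the traces. Thus $\widehat a$ and $\widehat c$ converge, and $\widehat f,\widehat h$ converge pointwise. By compactness of $\X$, they converge in $\X$.

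{\bf The solution.} The Schauder--Tychonoff theorem now gives a fixed point. At this point $C=\widehat C$ and $v=0$, so that
\[
V+W=U-\alpha y-\sum_kX_k[v_k]=U-\alpha y .
\]
By \eqref{traj}, $\gamma_j'=s_j'\,(U(\gamma_j)-\alpha\gamma_j)$. Each $s_j$ is an increasing diffeomorphism of $\R$ of class $C^{1,1/2}_{loc}$. Hence $\zeta_j=\gamma_j\circ s_j^{-1}$ solves \eqref{profile}; the condition at $-\infty$ follows from Proposition~\ref{prop_branches}(ii). Putting $v=0$ in \eqref{newton} gives \eqref{close}. The bounds \eqref{global} are contained in Propositions~\ref{prop_branches} and \ref{prop_velocity}. Finally, \eqref{local} follows from Proposition~\ref{prop_velocity} and from $v_k=0$, since $\nu-1\ge1/2$.

\section{The skeleton with three centres}\label{sec_three}

We now construct the skeleton used in Step~6.

\subsection{The centres}

Let $C=g=(2,2,g_3)$, with $g_3$ near $-1$, and write
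\[
b_1=m-d,\qquad b_2=m+d,\qquad b_3=m+d\xi,\qquad m,\xi\in\C,\quad d>0 .
\]
This parametrizes an open subset of a translate of the six-dimensional real space
\[
E\coloneqq\{(b,g)\colon b_2-b_1\in\R,\ g_1=g_2=0\}.
\]
The equations $F^0_k=0$ take the form
\[
P_k\coloneqq\sum_{l\ne k}\frac{g_l}{b_k-b_l}-(\kappa+i)\,\overline{b_k}=0 .
\]
We pass to the independent combinations $\sum_kg_kP_k$, $P_2-P_1$ and $2P_3-P_1-P_2$. With $\Lambda\coloneqq(\kappa+i)d^2$, they give
\begin{equation}\label{tri1}
(4+g_3)m+g_3d\xi=0,\qquad\Lambda(\xi^2-1)=\xi^2-1-g_3,
\end{equation}
and $\Lambda(\xi^2-1)\overline\xi=(4+g_3)\xi$. Using \eqref{tri1}, we replace the last equation by
\begin{equation}\label{tri2}
(|\xi|^2-4-g_3)\,\xi=(1+g_3)\,\overline\xi .
\end{equation}

We take $g_3=-1$ and $|\xi|^2=3$. Then \eqref{tri2} holds, the first equation in \eqref{tri1} determines $m$, and the second becomes
\begin{equation}\label{ray}
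1/\Lambda=1-\xi^{-2}.
\end{equation}
As $d$ varies, the left-hand side describes a ray from the origin, which makes the angle $\arcsin\big((1+\kappa^2)^{-1/2}\big)$ with the positive real axis. The right-hand side describes the circle of radius $1/3$ about $1$. For $\kappa>2\sqrt2$ the ray crosses the circle transversally. A crossing point gives a solution $b^*$ of (S1) with $\xi^2\notin\R$; in particular the three centres are distinct. For example, if $\kappa=3$ one can take $\xi^2=-3i$ and $d^2=3/10$.

\subsection{Nondegeneracy}

Let $(\dot m,\dot d,\dot\xi,\dot g_3)$ be in the kernel of the linearized equations. From \eqref{tri2} we get
\[
\big(2\re(\overline\xi\dot\xi)-\dot g_3\big)\,\xi=\dot g_3\,\overline\xi .
\]
Since $\xi^2\notin\R$, the numbers $\xi$ and $\overline\xi$ are linearly independent over $\R$. Hence $\dot g_3=0$ and $\re(\overline\xi\dot\xi)=0$. The linearization of \eqref{ray} then equates a vector tangent to the ray with a vector tangent to the circle. By transversality both vanish, so $\dot d=\dot\xi=0$, and \eqref{tri1} gives $\dot m=0$. Thus $L\colon E\to\C^3$ is injective, and so it is an isomorphism.

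\subsection{The angles}

It remains to find, for each $k$, a trajectory of $V^*$ that comes from infinity and converges to $b_k^*$. By \eqref{Vlocal}, the function $\log r+H/C$ decreases along the trajectories near a centre, at the rate $1+O(r^2)$. So backward trajectories do not approach the centres, and they exist for all times.

Outside a large disc, $|y|$ decreases along trajectories at a rate comparable to $|y|$. A backward trajectory therefore either stays in this disc or tends to infinity. The set of points of the first kind is bounded, and the backward flow maps it into itself. Since $\operatorname{div}V^*=-2$ away from the centres, that flow increases area. Hence this set has measure zero.

By \eqref{attract}, we can thus choose a point near $b_k^*$ whose trajectory $\zeta$ converges to $b_k^*$ and comes from infinity. As
\[
\frac{\mathrm d}{\mathrm ds}\log(\ee^{\alpha s}\zeta)=O(|\zeta|^{-2})\qquad\text{as }s\to-\infty,
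\]
the function $\ee^{\alpha s}\zeta$ has a nonzero limit at $-\infty$. After a shift of $s$, this limit has the form $\ee^{i\theta_k}$. The three trajectories are different, so the angles $\theta_1,\theta_2,\theta_3$ are distinct modulo $2\pi$. This proves (S2) with $k(j)=j$.

\section{Appendix -- The weak formulation}\label{sec_app}

Here we verify Step~5. By \eqref{profile} and Proposition~\ref{prop_branches}, the maps \eqref{ansatz} satisfy \eqref{BR} and describe disjoint embedded curves of the required regularity. From \eqref{global} we get
\[
|Z_j(\varrho,t)-Z_j(\varrho,0)|\lesssim\lambda(t),\qquad|u(x,t)|\lesssim\sum_k|x-x_k(t)|^{p-1}.
\]
The first bound gives the uniform convergence to \eqref{data}. By dominated convergence in \eqref{BS}, for each $t_0\ge0$ we have $u(x,t)\to u(x,t_0)$ for almost every $x$ as $t\to t_0$. By the second bound, $u(\cdot,t)$ is bounded in $L^{2+p}_{loc}$, uniformly in $t$. Hence $u\in C([0,\infty);L^2_{loc})$. Moreover, $\operatorname{div}u=0$, and $\omega\coloneqq\operatorname{curl}u$ is the sum of the images of the measures $\mathrm d\Gamma_j$ under $Z_j(\cdot,t)$.

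It remains to prove \eqref{weak}. We write $\varphi=\nabla^\perp\eta$ with $\eta\in C_c^\infty(\R^2\times(0,\infty))$.

Suppose first that $\nabla\eta$ vanishes near the curves $x=x_k(t)$. Away from these curves the sheet is a locally finite union of arcs. The field $u$ is irrotational between the arcs and continuous up to each side, and its normal component does not jump. Comparing the jumps on the two sides of the following identity, we find that there
\[
\operatorname{div}(u\otimes u)=\tfrac12\nabla|u|^2+\{u\}^\perp\omega
\]
in the sense of distributions, where $\{u\}$ is the mean of the traces. By \eqref{BR}, $\{u\}=\partial_tZ_j$ on the $j$-th branch. The left-hand side of \eqref{weak} therefore equals
\[
-\sum_j\int_0^\infty\!\!\int_0^\infty\big(\partial_t\eta+\partial_tZ_j\cdot\nabla\eta\big)(Z_j,t)\dd\Gamma_j\dd t
=-\sum_j\int_0^\infty\!\!\int_0^\infty\frac{\mathrm d}{\mathrm dt}\,\eta(Z_j,t)\dd t\dd\Gamma_j=0 .
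\]

For a general $\eta$ and small $\varepsilon>0$, we set
\[
\eta_{k,\varepsilon}\coloneqq\chi\Big(\frac{x-x_k(t)}\varepsilon\Big)\big(\eta(x,t)-\eta(x_k(t),t)\big).
\]
The previous case applies to $\eta-\sum_k\eta_{k,\varepsilon}$. It thus suffices to show that the contribution of $\varphi_\varepsilon\coloneqq\nabla^\perp\eta_{k,\varepsilon}$ to \eqref{weak} tends to $0$ with $\varepsilon$. In the rest of the proof the constants may depend on $\eta$.

We have $|\nabla\varphi_\varepsilon|\lesssim1/\varepsilon$ and $|(\partial_t+\dot x_k\cdot\nabla)\varphi_\varepsilon|\lesssim1$. With $z=x-x_k(t)$, the expansion \eqref{local} becomes
\[
\widetilde u\coloneqq u-\dot x_k=u_k+O(|z|^{1/2}),\qquad u_k\coloneqq iC_k|z|^p/\overline z .
\]
Since $\operatorname{div}\widetilde u=0$, the spatial integral in \eqref{weak} equals
\[
\int u\cdot(\partial_t+\dot x_k\cdot\nabla)\varphi_\varepsilon+\int\widetilde u\cdot(\widetilde u\cdot\nabla)\varphi_\varepsilon .
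\]
The first term is $O(\varepsilon^{1+p})$. In the second we may replace $\widetilde u$ by $u_k$, with an error $O(\varepsilon^{1/2})$. The resulting integral vanishes. Indeed, with $P\coloneqq-C_k^2|z|^{2p-2}/(2-2p)$, the distribution $\operatorname{div}(u_k\otimes u_k)+\nabla P$ is supported at $z=0$ and is homogeneous of the non-integer degree $2p-3$, so it is zero. This proves \eqref{weak}. \hfill$\square$

\end{document}
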